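\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{times}

\def\dbar{\bar\partial}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\FF{{\mathcal F}}
\def\GG{{\mathcal G}}
\def\JJ{{\mathcal J}}
\def\LL{{\mathcal L}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\numberwithin{equation}{section}

\title[]{Lelong numbers, extension of vector bundles and quotient singularities.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A vector bundle given outside an analytic set, with a singular metric of positive or negative curvature whose first Chern current has finite mass, determines a coherent sheaf filtered by Lelong numbers. Under a sharp integrability condition on the determinant, this sheaf is locally free and the metric has a diagonal normal form. On a variety with log terminal singularities, the vanishing of one Lelong number forces the bundle to be an orbifold bundle. This characterizes quotient singularities by a one-sided curvature condition.
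\end{abstract}

\maketitle

\section{Introduction.}

For line bundles, two classical results describe how a positively or negatively curved metric behaves near a divisor. By the theorem of Skoda and El Mir, the curvature extends as a closed current when it has finite mass. By Siu's theorem, a local weight then splits into a logarithmic pole, measured by a Lelong number, and a remainder with no pole along the divisor. In higher rank the curvature of a singular metric need not even be a measure, \cite{Raufi}. Berndtsson, \cite{B}, proposed to work instead with the filtration of the sections by their Lelong numbers. For circle invariant metrics over the disk he proved that this filtration determines the integrability of the dual metric.

We will show that, in any dimension and with no symmetry, Lelong numbers determine much more. They produce the bundle itself at the points where it is not given, together with a normal form for the metric. On a singular space they detect whether the bundle, or the space, is locally a finite quotient.

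\begin{df} A negatively curved singular metric $g$ on a holomorphic vector bundle $F$ assigns to each fiber a nonnegative hermitian form $\|\cdot\|^2$, in such a way that $\log\|u\|^2$ is plurisubharmonic for every local holomorphic section $u$, and $\det g>0$ almost everywhere. The dual metric $\|\cdot\|_*$ on $F^*$ is then said to be positively curved.
\end{df}

For smooth metrics this is semidefiniteness of the curvature in the sense of Griffiths. The exterior powers of $g$ are again negatively curved (see \cite{BP}, \cite{Raufi}, \cite{PT}), so
$$
T=dd^c\log\det g
$$
is a closed positive current. We normalize so that $dd^c\log|f|^2$ is the divisor of $f$ and $\log|z|^2$ has Lelong number one. Most results will be stated for negative curvature, the positive case being dual.

Let $X$ be a complex manifold of dimension $n$, and $\Sigma$ a nowhere dense analytic subset. Let $D_i$ be the components of $\Sigma$ of codimension one, with local equations $f_i$. (In local statements, different branches count as different components.) We suppose that $F$ has rank $r$ and that $F$ and $g$ are {\it only defined over} $X\setminus\Sigma$. For a real multi-index $b$ we write $|f|^b=\prod|f_i|^{b_i}$. Operations on multi-indices are componentwise, and a number stands for a constant multi-index.

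\begin{df} $F_b$ is the sheaf on $X$ whose sections over $V$ are the meromorphic sections $u$ of $F$ over $V\setminus\Sigma$ such that $\|u\|\,|f|^{-b}$ is locally bounded on $V$. The Lelong number $\nu_i(u)$ of such a section $u\neq0$ is the generic Lelong number of $\log\|u\|^2$ along $D_i$.
\end{df}

Here $\nu_i(u)$ is a real number, possibly negative, which makes sense since $\log\|u\|^2-\log|f|^{2b}$ extends plurisubharmonically. If a section of bounded norm has a pole along a hypersurface of $X\setminus\Sigma$, then by Hadamard's inequality $T$ has Lelong number at least one along it. When there is no such hypersurface, for instance when $g$ is continuous and positive definite, $F_b$ is therefore an extension of $F$.

\begin{thm} Assume that $T$ has locally finite mass near $\Sigma$. Then each $F_b$ is a coherent reflexive sheaf of rank $r$ on $X$. The Lelong numbers along $D_i$ of the local sections of these sheaves form a set $W_i\subset\R$ which is a union of at most $r$ cosets of $\Z$.
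\end{thm}

The hypothesis is necessary for $F_b$ to be a coherent extension of $F$. Indeed, if $u_1,\dots,u_r$ are then generically independent local sections, the function $\log\|u_1\wedge\dots\wedge u_r\|^2-r\log|f|^{2b}$ is plurisubharmonic across $\Sigma$, and its $dd^c$ dominates $T$.

We call the elements of $W_i$ {\it weights}, and let $\delta_i\in(0,1]$ be the smallest distance between two of them. The extension of $T$ by zero is closed, so it has a local plurisubharmonic potential $\varphi$, with generic Lelong number zero along each $D_i$. Our main result says that this one function controls the whole structure.

\begin{thm} In the situation of Theorem 1.1, put $p=\min(n,r)+1$ and assume that
\be\label{int}
e^{-p\varphi}|f|^{2\delta-2}\quad\text{is integrable near }x.
\ee
Then all the sheaves $F_b$ are locally free at $x$. If moreover $\bigcup D_i=\{z_1\cdots z_l=0\}$ in coordinates at $x$, there are sections $u_1,\dots,u_r$ and exponents $a_1,\dots,a_r\in[0,1)^l$ such that the following hold near $x$:

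a. $$F_b=\bigoplus_j\OO\, z^{\lceil b-a_j\rceil}u_j\quad\text{for all }b,$$

b. $$C^{-1}e^{\varphi}\sum|\xi_j|^2|z|^{2a_j}\leq\Big\|\sum\xi_ju_j\Big\|^2\leq C\sum|\xi_j|^2|z|^{2a_j}\quad\text{for }\xi\in\C^r,$$

c. $$\log\|u_1\wedge\dots\wedge u_r\|^2=\varphi+\sum_j\log|z|^{2a_j}+O(1).$$
\end{thm}

In the normal crossing case, (\ref{int}) holds whenever $\varphi$ has Lelong number zero at $x$, by Skoda's lemma and H\"older's inequality. This applies at almost every point of $D_i$, and (c) then says that the Lelong number of the determinant is the sum of the Lelong numbers of the bundle. We will see that for $2\leq r<n$ the exponent $p$ cannot be lowered. We do not know its best value when $r\geq n$.

The closest earlier result is the prolongation theorem for acceptable bundles, due to Cornalba and Griffiths, \cite{CG}, Simpson, \cite{S1}, and Mochizuki, \cite[Chapter 21]{Mo}; see \cite{FFO1}, \cite{FFO2} for its most recent form. There the metric is smooth and the full curvature tensor is bounded, from both sides, by the Poincar\'e metric. The extension theorems of Bando and Siu, \cite{BS}, and Biquard, \cite{Bi}, use integral bounds on the full curvature. Theorems 1.1 and 1.2 need no regularity and only a bound from one side. They contain Mochizuki's theorem and his norm estimate as a special case.

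Next we let $X$ be singular. A plurisubharmonic function $\varphi$ on $X$ has {\it Lelong number zero} at $x$ if there is no $\epsilon>0$ such that $\varphi\leq\epsilon\log|z-x|^2+O(1)$ in a local embedding.

\begin{thm} Let $x$ be a point of a complex algebraic variety with Kawamata log terminal (klt) singularities. Let $F$ be a holomorphic vector bundle over $U\setminus\Sigma$, where $U$ is a neighbourhood of $x$ and $\Sigma\supset U_{sing}$ is analytic of codimension at least two. Up to shrinking $U$, the following are equivalent:

a. $F$ has a negatively curved singular metric with $T=dd^c\varphi$, where $\varphi$ is plurisubharmonic on $U$ and has Lelong number zero at $x$.

b. $F^*$ has such a metric.

c. $F$ becomes trivial on a finite Galois cover $\tilde U\to U$, with $\tilde U$ normal, which is unramified over $U\setminus\Sigma$.
\end{thm}

\begin{cor} Such a point $x$ is a quotient singularity if and only if the tangent or the cotangent bundle of $U_{reg}$ has a metric as in (a). In particular, $x$ is a quotient singularity if $U_{reg}$ has a K\"ahler metric $\omega$ such that $\omega$ and ${\rm Ric}\,\omega$ have bounded potentials, and the holomorphic bisectional curvature is bounded from above or from below.
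\end{cor}

Thus the bisectional curvature of a singular K\"ahler--Einstein metric in the sense of \cite{EGZ} is unbounded in both directions at every klt point which is not a quotient singularity. Neither hypothesis can be dropped. Every reflexive sheaf embeds locally in a free one, and so has some negatively curved metric. At a cusp of a ball quotient, which is log canonical and not a quotient singularity, the hyperbolic metric satisfies (a) with $\varphi$ of size $-\log(-\log|z|)$.

Related results were known under flatness assumptions. Greb, Kebekus and Peternell, \cite{GKP}, extend flat bundles across klt singularities after a finite cover. With Taji, \cite{GKPT}, they prove that a bundle on a resolution descends if it is numerically flat on the fibers. Wu, \cite{Wu}, proves that a strongly pseudoeffective reflexive sheaf with $c_1=0$ on a compact K\"ahler manifold is locally free. Theorem 1.3 is local and allows nonzero curvature.

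Theorems 1.1 and 1.2 are proved in the next section. The main step is to extend the identity endomorphism of $F$ from the diagonal by the Ohsawa--Takegoshi theorem; the use of the diagonal is borrowed from \cite{DEL}. Section 3 treats acceptable bundles and reflexive sheaves. There we also prove that a positively curved reflexive sheaf on a manifold is locally free wherever its determinant has Lelong number less than one, which is sharp. Theorem 1.3 is proved in Section 4.

\section{The proof of theorems 1.1 and 1.2}

We use the following standard facts freely, see \cite{D1}, \cite{D3}. A plurisubharmonic function extends across an analytic set if it is locally bounded from above, or if the set has codimension at least two. It is bounded by $\gamma\log|f|^2+O(1)$ if and only if its generic Lelong numbers along $\{f=0\}$ are at least $\gamma$ (Siu). Finally, $e^{-\psi}$ is integrable near points where $\psi$ has Lelong number less than one (Skoda).

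\begin{lma} Let $H=\{h=0\}$ be a reduced hypersurface in an open set $V\subset\C^n$, and let $\psi$ be plurisubharmonic on $V\setminus H$.

(i) If $e^\psi$ is locally integrable on $V$, then $\psi+\log|h|^2$ is locally bounded above on $V$.

(ii) Suppose that $\psi+\phi$ is locally bounded above on $V$, where $\phi$ is plurisubharmonic on $V$. Then near each point $\psi+N\log|h|^2$ is bounded above for some $N$. If $dd^c\phi$ has no mass on $H$ we can take $N=0$.
\end{lma}
\begin{proof} For (i) it is enough to look at smooth points of $H$, where we take $h$ as the first coordinate. The bound is then the mean value inequality for $e^\psi$ on polydisks with first radius $|h|/2$ and the other radii fixed.

In (ii), $e^{\psi/N}\leq Ce^{-\phi/N}$ is integrable near the given point if $N$ is large. By (i), $\psi_1=\psi+N\log|h|^2$ extends plurisubharmonically. If $dd^c\phi$ has no mass on $H$, the inequality $\psi_1+\phi\leq N\log|h|^2+O(1)$ shows that the generic Lelong numbers of $\psi_1$ along $H$ are at least $N$.
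\end{proof}

The theorems are local, and we begin by enlarging $\Sigma$ near $x$. We add the finitely many hypersurfaces along which $\varphi$ has generic Lelong number at least $1/p$, and subtract the corresponding poles from $\varphi$. We also add a hypersurface which contains the components of $\Sigma$ of higher codimension and carries no mass of $dd^c\varphi$; a very general combination of their equations defines one. Sections of bounded norm now have no poles outside the new $\Sigma$.

If the new components are given the exponent zero, the sheaves $F_b$ do not change. This is because the coefficients $\xi_j$ of a bounded section in a local frame of $F$ satisfy $|\xi_j|^2\det g\leq C$, so they are meromorphic by Lemma 2.1. Under (\ref{int}), no hypersurfaces of the first kind occur near $x$. Along those of the second kind all weights are integers, by Hadamard's inequality, so they have $\delta_i=1$ and (\ref{int}) is not affected.

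We may thus work in a small ball $U$ around $x$, with all data defined near $\bar U$, and assume that $\Sigma=\bigcup D_i$, that each $D_i$ is irreducible in $U$, and that $\varphi\leq0$. The domain $\Omega=U\setminus\Sigma$ is pseudoconvex. Put $k=p-1=\min(n,r)$. For real multi-indices $\alpha$ and $\beta$, let $\HH_\alpha$ and $\KK_\beta$ be the spaces of holomorphic sections of $F$ and $F^*$ over $\Omega$ such that
\be\label{spaces}
\int_\Omega\|u\|^2e^{-k\varphi}|f|^{-2\alpha}<\infty,\qquad\int_\Omega\|s\|_*^2\,e^{-\varphi}|f|^{-2\beta}<\infty,
\ee
respectively.

\begin{lma} (i) The values of the sections in $\KK_\beta$ span $F^*_y$ at every $y\in\Omega$ with $\varphi(y)>-\infty$.

(ii) If $q$ is holomorphic on $U$ and
\be\label{diag}
\int_U|q|^2e^{-p\varphi}|f|^{-2(\alpha+\beta)}<\infty,
\ee
there are $u_j\in\HH_\alpha$ and $s_j\in\KK_\beta$ such that $q\,{\rm Id}_F=\sum_ju_j\otimes s_j$, locally uniformly on $\Omega$.
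\end{lma}
\begin{proof} We use the Ohsawa--Takegoshi theorem in the following form, \cite{Oh}, \cite{GZ}. Consider a bundle with a smooth Nakano semipositive metric over a bounded pseudoconvex domain. Then every holomorphic $L^2$-section over the intersection with an affine subspace extends to the domain, with an $L^2$-estimate whose constant depends only on the dimension and the diameter.

Suppose first that $g$ is smooth and positive definite. Then $F^*$ is Griffiths semipositive, so by theorems of Demailly--Skoda and Demailly, \cite[VII.8 and VII.9]{D1}, the bundles $F^*\otimes\det F^*$ and $F\otimes(\det F^*)^k$ are Nakano semipositive. On $\Omega$, $dd^c\varphi$ is the curvature of $\det F^*$ and the functions $\log|f_i|$ are pluriharmonic. Hence the two weighted metrics in (\ref{spaces}) are Nakano semipositive, and so is their product on $F\boxtimes F^*$ over $\Omega\times\Omega$.

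In general we regularize. Since $\Omega$ is Stein, $F$ is a direct summand of a trivial bundle. We pull back $g$ by the projection onto $F$, convolve with a radial approximate identity, add a small multiple of the euclidean metric, and restrict to $F$. This gives smooth negatively curved metrics $g_\nu$ decreasing to $g$, defined on pseudoconvex domains that exhaust $\Omega$. The functions $\varphi_\nu=\varphi+\log(\det g_\nu/\det g)$ are smooth and decrease to $\varphi$. Both weighted metrics {\it increase} with $\nu$; for the first one this is because $g_\nu/\det g_\nu$ is the metric induced by $g_\nu^*$ on $\Lambda^{r-1}F^*$. Extensions with a uniform estimate therefore have a locally uniformly convergent subsequence, and the limit satisfies the estimate for the singular metric.

Extension from a point gives (i). For (ii), we regard $q\,{\rm Id}_F$ as a section of $F\boxtimes F^*$ over the diagonal. The identity has norm $\sqrt r$ for every $g_\nu$, so the squared $L^2$-norms over the diagonal are at most a constant times (\ref{diag}). We get a holomorphic $L^2$-extension to $\Omega\times\Omega$. Expanding it in an orthonormal basis $u_j$ of $\HH_\alpha$, we write it as $\sum u_j(z)\otimes s_j(w)$ with $s_j\in\KK_\beta$. The series converges in $L^2$, hence locally uniformly, and we put $w=z$.
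\end{proof}

Notice that $\|s\|^2_*e^{\varphi}$ has plurisubharmonic logarithm, since up to a flat factor it is the squared norm of $s$ as a section of $\Lambda^{r-1}F$. As $\varphi\leq0$, Lemma 2.1(i) gives, locally on $U$,
\be\label{growth}
\|u\|^2\leq C|f|^{2\alpha-2}\quad(u\in\HH_\alpha),\qquad\|s\|_*^2\,e^{\varphi}\leq C|f|^{2\beta-2}\quad(s\in\KK_\beta).
\ee
If $u$ is a local section of $F_b$ and $s\in\KK_\beta$, it follows that $|\langle s,u\rangle|^2e^\varphi\leq C|f|^{2(b+\beta-1)}$. By Lemma 2.1(ii) we may drop the factor $e^\varphi$. Hence
\be\label{pair}
s\in\KK_\beta\ \text{ defines a homomorphism }F_b\to\OO_U\ \text{ if }\ b+\beta>0.
\ee
Taking $r$ sections that are independent at one point, by Lemma 2.2(i), we get an injection $\iota:F_b\to\OO^r_U$.

For the moment we let $W_i$ be the set of numbers $\nu_i(u)$, where $u$ is a nonzero section of some $F_b$ over {\it all} of $U$. Multiplication by powers of $f_i$ shows that $W_i$ is a union of cosets of $\Z$. There are at most $r$ of them. Indeed, because of $\iota$, any $r+1$ sections satisfy a nontrivial relation $\sum q_ju_j=0$ with $q_j$ holomorphic on $U$. Since $\nu_i(u+u')\geq\min(\nu_i(u),\nu_i(u'))$, two nonzero terms in this relation must have the same Lelong number.

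Given $b$, we can therefore choose $\gamma$, with $0<\gamma_i<1$, so that
\be\label{gap}
[b_i-\gamma_i,b_i)\cap W_i=\emptyset\quad\text{for all }i.
\ee
Let $\JJ$ be the sheaf of holomorphic germs $q$ such that $|q|^2e^{-p\varphi}|f|^{2\gamma-2}$ is locally integrable. This is a multiplier ideal, hence coherent. Its weight has generic Lelong number less than one along every hypersurface, so its zero set $V(\JJ)$ has codimension at least two.

\begin{prop} $F_b$ is coherent and reflexive on $U$, and locally free outside $V(\JJ)$. Every local section $s$ of its dual sheaf satisfies
\be\label{dual}
\|s\|_*^2\,e^{\varphi}\leq C|f|^{-2b-2}.
\ee
\end{prop}
\begin{proof} Choose $\eta>0$ so small that (\ref{gap}) holds with $\gamma+\eta$ in place of $\gamma$, and put
$$
\alpha=b+1-\gamma-\eta,\qquad\beta=\eta-b.
$$
Any section $q$ of $\JJ$ near $\bar U$ satisfies (\ref{diag}), so $q\,{\rm Id}=\sum u_j\otimes s_j$. By (\ref{growth}), $\nu_i(u_j)\geq b_i-\gamma_i-\eta$. Since $\nu_i(u_j)\in W_i$, this forces $\nu_i(u_j)\geq b_i$, that is, $u_j\in F_b(U)$. By (\ref{pair}), each $s_j$ maps $F_b$ to $\OO$.

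Let $\GG\subset F_b$ be the subsheaf generated by $F_b(U)$. Its image under $\iota$ is coherent, by the strong Noetherian property. If $u$ is any germ of $F_b$, then
$$
q\,\iota(u)=\sum\langle s_j,u\rangle\,\iota(u_j).
$$
The terms are holomorphic, and the series converges locally uniformly outside $\Sigma$. By the maximum principle it does so across $\Sigma$. Submodules of $\OO^r$ are closed under such limits, so $qu\in\GG$. Thus $F_b=\GG$ outside $V(\JJ)$. Sections of $F_b$ extend across analytic sets of codimension two, since holomorphic and plurisubharmonic functions do. Hence $F_b=\GG^{**}$, which is coherent and reflexive.

If $y\notin V(\JJ)$, we choose $q$ with $q(y)\neq0$. Near $y$,
$$
P_M=q^{-1}\sum_{j\leq M}u_j\otimes s_j
$$
is an endomorphism of $F_b$ which factors through $\OO^M$. Its determinant is holomorphic and tends to $1$ outside $\Sigma$, hence everywhere near $y$. For $M$ large, $P_M$ is thus an isomorphism in codimension one, and so an automorphism of the reflexive sheaf $F_b$ near $y$. It follows that $F_b$ is a direct summand of $\OO^M$, hence free, and that $s_1,\dots,s_M$ generate its dual. Now (\ref{growth}) gives (\ref{dual}) outside $V(\JJ)$, and the bound extends across this set since it has codimension two.
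\end{proof}

By Cartan's Theorem A, each $F_b$ is generated by its sections over $U$. So $F_b$ does not change when we round each $b_i$ up to $W_i$, and the Lelong numbers of all {\it local} sections lie in $W_i$. In particular $W_i$ does not depend on $U$, and Theorem 1.1 is proved.

Now assume (\ref{int}). By the openness theorem, \cite{B-open}, a power greater than one of the function in (\ref{int}) is integrable near $x$. By H\"older's inequality, (\ref{int}) then holds with some $\gamma<\delta$ in place of $\delta$. If all $b_i$ are weights, this $\gamma$ satisfies (\ref{gap}), and $x\notin V(\JJ)$. Hence every $F_b$ is free at $x$.

For the rest of the proof the original components are $\{z_i=0\}$, $1\leq i\leq l$, and the added ones keep the exponent zero. Statement (a) follows from a lemma of a kind familiar in the theory of parabolic bundles.

\begin{lma} If all $F_b$ are free at $x$, there are $u_j$ and $a_j$ such that (a) holds.
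\end{lma}
\begin{proof} We work with stalks at $x$ and indices $b\in\prod W_i$. Let $b^{(i)}$ be obtained from $b$ by moving $b_i$ to the next larger weight, and put
$$
R_m=\OO_x/(z_1,\dots,z_m),\qquad Q^m_b=F_b\Big/\sum_{i\leq m}F_{b^{(i)}}.
$$
We claim that $Q_b^m$ is free over $R_m$, and that the ranks add up to $r$ when $b_1,\dots,b_m$ run through the weights in $[0,1)$ and the other entries are fixed. For $m=0$ this is the hypothesis.

Assume the claim for $m$, and let $b_{m+1}$ vary. The natural maps between consecutive modules $Q^m_b$ compose, over one period, to multiplication by $z_{m+1}$. Any of them can be placed first in such a period, so they are all injective. Their cokernels are the modules $Q^{m+1}_b$. These have projective dimension at most one over $R_m$ and are killed by $z_{m+1}$, so they are free over $R_{m+1}$ by the Auslander--Buchsbaum formula. Over one period they are the graded pieces of a filtration of $Q^m_b/z_{m+1}Q^m_b$, which proves the claim for $m+1$.

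We now lift bases of the modules $Q^l_a$, $a\in[0,1)^l$, and get $r$ elements $u_j\in F_{a_j}$. Let $N_b\subset F_b$ be generated by the $z^{\lceil b-a_j\rceil}u_j$. Then $F_b=N_b+\sum_iF_{b^{(i)}}$ for every $b$. Iterating, we get $F_b=N_b+\sum z_iF_b$, so $F_b=N_b$ by Nakayama's lemma. The sum defining $N_b$ is direct since the rank is $r$. Up to multiplication by monomials there are only finitely many sheaves $F_b$, so (a) holds in a fixed neighbourhood of $x$.
\end{proof}

The upper bound in (b) just says that $u_j\in F_{a_j}$. By (a), the element $u_j^*$ of the dual frame maps $F_b$ to $\OO$ for $b=a_j-1+\epsilon$. Using (\ref{dual}) and letting $\epsilon\to0$, we see that $\log\|u_j^*\|_*^2+\varphi$ has generic Lelong number at least $-a_{j,i}$ along $D_i$. Hence
$$
\|u^*_j\|_*^2\leq Ce^{-\varphi}|z|^{-2a_j},
$$
which is the lower bound in (b). Finally,
$$
\psi=\log\|u_1\wedge\dots\wedge u_r\|^2-\varphi-\sum\log|z|^{2a_j}
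$$
is pluriharmonic outside $\Sigma$. By (b), both $\psi+\varphi$ and $-\psi+(r-1)\varphi$ are bounded above, so $\psi$ is bounded by Lemma 2.1(ii). This is (c), and Theorem 1.2 is proved.

\section{Example 1: Acceptable bundles and reflexive sheaves.}

Let $F$ be a bundle over $(\Delta^*)^l\times\Delta^{n-l}$, and put
$$
L=\prod_{i\leq l}\log(1/|z_i|^2),\qquad\chi=\sum_{i\leq n}|z_i|^2-\log L.
$$
Near the origin, $\chi$ is plurisubharmonic with vanishing Lelong numbers, and $dd^c\chi$ is comparable to the Poincar\'e metric. We say that the curvature of a metric $g$ is {\it bounded on one side} if $ge^{N\chi}$ or $g^*e^{N\chi}$ is negatively curved for some $N$.

\begin{cor} Assume that the curvature of $g$ is bounded on one side, and that $\det F$ has a frame $e$ with $\log\|e\|^2=\log|z|^{2c}+O(\log L)$ for some $c\in\R^l$. Then near the origin $F$ has a holomorphic frame $u_j$ such that, for some $M$ and some $a_j\in\R^l$,
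\be\label{weak}
L^{-M}\sum|\xi_j|^2|z|^{2a_j}\lesssim\Big\|\sum\xi_ju_j\Big\|^2\lesssim L^{M}\sum|\xi_j|^2|z|^{2a_j}.
\ee
In particular, the sections that are $O(|z|^{b-\epsilon})$ for all $\epsilon>0$ form a locally free sheaf.
\end{cor}
\begin{proof} The statement is self-dual, so we may assume that $ge^{N\chi}$ is negatively curved. By Lemma 2.1(ii), $\varphi=\log\|e\|^2-\log|z|^{2c}+rN\chi$ extends plurisubharmonically. It is bounded below by $N'\chi-C$ for some $N'$, so its Lelong numbers vanish and Theorem 1.2 applies.
\end{proof}

A smooth metric is acceptable when its curvature is bounded on both sides. Then the assumption on $\det F$ is automatic. Indeed, the current $T$ of $ge^{N\chi}$ satisfies $0\leq T\leq N'dd^c\chi$, so it has finite mass and $N'\chi-\varphi$ is plurisubharmonic, hence bounded above. Again Theorem 1.2 gives (\ref{weak}). This is the prolongation theorem and the weak norm estimate of \cite[Chapter 21]{Mo} and \cite{FFO2}.

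The next example shows that finite mass alone does not give local freeness. Let $n=r+1\geq3$ and choose $\delta_i\in(0,1/2]\cup\{1\}$. Outside the coordinate hyperplanes, consider
\be\label{ex}
F=\Big\{\eta\in\C^n;\ \sum\eta_i=0\Big\},\qquad\|\eta\|^2=\sum|\eta_i|^2|z_i|^{-2\delta_i}.
\ee
The weights along $z_i=0$ are $0$ and $-\delta_i$ modulo $\Z$, so $\delta_i$ has the same meaning as before. By the Cauchy--Binet formula, $\varphi=\log\sum|z_i|^{2\delta_i}$. The function $e^{-t\varphi}|z|^{2\delta-2}$ is integrable at the origin precisely when $t<r+1$. But $F_0$ is the module of relations between $z_1,\dots,z_n$, which is not free. Adding extra variables, we see that the exponent in Theorem 1.2 is sharp whenever $2\leq r<n$.

When there is no divisor, Theorem 1.2 says that a reflexive sheaf with a negatively curved metric is locally free wherever $(\det g)^{-p}$ is locally integrable. In this case we can also find the exact threshold for the Lelong number, by a different argument.

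\begin{thm} Let $\FF$ be a reflexive sheaf on a complex manifold, with a positively or negatively curved singular metric on its locally free locus. Then $\FF$ is locally free at every point where the curvature current of the determinant, taken with positive sign, has Lelong number less than one.
\end{thm}

By (\ref{ex}) with all $\delta_i=1$, the constant is best possible. The theorem applies for instance to the reflexive hulls of direct images of relative pluricanonical bundles, with the metrics of \cite{PT}.

\begin{proof} We may assume that the curvature is negative. Let $\varphi=\log\|e\|^2$, where $e$ generates the line bundle $\det\FF$. The Lelong number is computed on a generic line. We can therefore choose coordinates $(t,y)\in\Delta\times B$, centered at the point, such that $\varphi(\cdot,0)$ has Lelong number less than one at $t=0$, and $\FF$ is locally free along $\Delta^*\times\{0\}$.

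Choose $r$ sections of the dual sheaf which are generically independent on this line. They give an inclusion $\FF\subset\OO^r$, with quotient $Q$. After shrinking, the support of $Q$ is finite over $B$, lies in $|t|<1/2$, and meets $y=0$ at most at the origin. Since $\FF$ is reflexive, the associated subvarieties of $Q$ are hypersurfaces, so $Q$ is coherent and torsion free as an $\OO_B$-module. It is enough to prove that it is free over $\OO_B$. For then $\FF$ is flat over $B$ and restricts to subsheaves of $\OO^r_\Delta$ on the disks, so it is locally free.

Let $B'\to B$ be a proper modification, with $B'$ smooth, such that the pull-back of $Q$ modulo torsion is a locally free $\OO_{B'}$-module $Q'$. For the reason just given, the kernel $\FF'$ of $\OO^r\to Q'$ is locally free on $\Delta\times B'$. It agrees with the pull-back of $\FF$ over a dense Zariski open subset of $B'$, and also where $|t|>1/2$. By the maximum principle on the disks, the pull-back of $g$ is locally bounded on $\FF'$. The ideal $\det\FF'\subset\OO$ and the pull-back of $\det\FF$ define divisors that are finite over $B'$ and agree over a dense open set. Hence they are equal, and $e$ generates $\det\FF'$.

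If $y'\in B'$ lies over $0$, the restriction of $\FF'$ to $\Delta\times\{y'\}$ is therefore a subsheaf $M\subset\OO_\Delta^r$ on which $g(\cdot,0)$ is bounded, with a determinant of Lelong number less than one at the origin. By the remark before Theorem 1.1, $M$ consists of {\it all} sections that are meromorphic at $t=0$ and have bounded norm. So $M$ does not depend on $y'$.

Choose $v_1,\dots,v_d\in\OO_\Delta^r$ giving a basis of $\OO_\Delta^r/M$. They form a basis of $Q'$ near the whole fiber over $0$. Any germ of $Q$ thus equals $\sum c_jv_j$ in $Q'$, with $c_j$ holomorphic near this fiber. The $c_j$ descend to $B$, and the equality holds in $Q$ since $Q$ is torsion free. Hence the $v_j$ form a basis of $Q$.
\end{proof}

\subsection{The disk.}

When $n=1$ and $\Sigma=\{0\}$, condition (\ref{int}) always holds. Every power of $e^{-\varphi}$ is integrable near $0$, so Theorem 1.2(b) shows that a meromorphic section $s$ of the dual bundle satisfies
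$$
\int_0\|s\|_*^2\,|z|^{2\gamma-2}<\infty
$$
if and only if ${\rm ord}_0\langle s,u_j\rangle+\gamma>a_j$ for all $j$. This is the relation between Lelong numbers and integrability of \cite{B}, without circle invariance.

In \cite[Section 3.1]{B} the question is raised whether this relation persists in infinite rank when the filtration is Noetherian. Without further assumptions it does not. Take the fiber $\ell^2$ and
$$
\|u\|^2_z=\sum_{j\geq1}|u_j|^2\max(|z|,e^{-j})^2.
$$
Every nonzero vector has Lelong number zero, so one would expect integrability for all $\gamma>0$. But for $0<\gamma<1$ and a constant section $s$, the integral is comparable to $\sum|s_j|^2e^{2j(1-\gamma)}$. If $|s_j|^2=j^{-2}e^{-j}$, it is finite exactly when $\gamma\geq1/2$, which is not even an open condition.

\section{Example 2: Quotient singularities.}

In this section we prove Theorem 1.3. Suppose first that (c) holds. The Galois group acts on a frame by invertible holomorphic matrices, which extend to $\tilde U$ by normality. Averaging the trivial metric over the group, we get an invariant negatively curved metric with $\log\det g$ bounded. This gives (a). Since (c) is self-dual, it remains to prove that (a) implies (c), and we may assume $n\geq2$.

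By Braun's theorem, \cite{Br}, $\pi_1(U_{reg})$ is finite when $U$ is a small ball in our variety $X$. We replace $U$ by the corresponding normal Galois cover. The new germ is again klt, \cite[Proposition 5.20]{KM}, and algebraic, by Artin's comparison theorem. Hypothesis (a) is preserved, by \L ojasiewicz' inequality. So we may assume that $x$ has arbitrarily small neighbourhoods $U$ with $U_{reg}$ simply connected, and we have to prove that $F$ is trivial. With the metric $e^{-\varphi}\det g$, the bundle $\det F$ is flat. Since $U\setminus\Sigma$ is simply connected, it has a frame $e$ with $\|e\|^2=e^\varphi$.

Let $\pi:Y\to X$ be a log resolution of $X$ and of the maximal ideal of $x$, obtained by blowing up centers over $X_{sing}\cup\{x\}$. The fiber $Z=\pi^{-1}(x)$ is a divisor. Let $E_i$ be the components of the exceptional divisor in $\pi^{-1}(U)$, where $U$ is so small that they all meet $Z$. There is a divisor $A=\sum\alpha_iE_i$, with all $\alpha_i>0$, such that $-A$ is $\pi$-ample.

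We still write $F$, $g$ and $\varphi$ for the pull-backs to $Y$. By \cite[Appendix A]{BBEGZ}, $\varphi$ has Lelong number zero at every point of $Z$. After shrinking $U$, Theorem 1.2 therefore gives vector bundles $F_b$ on $\pi^{-1}(U)$, with local frames $u_j$ and exponents $a_j$. By part (c) of that theorem,
\be\label{det}
u_1\wedge\dots\wedge u_r=({\rm unit})\cdot z^{a_1+\dots+a_r}e.
\ee
We will show first that the weights are rational, and then that they are integers. The link between Lelong numbers and degrees is the following.

\begin{lma} Let $\Gamma$ be a compact irreducible curve in a complex manifold, and $R$ a closed positive $(1,1)$-current with Lelong number zero at some point of $\Gamma$. Then $R\cdot\Gamma\geq0$.

Suppose in addition that $\Gamma$ is smooth, and that at finitely many points $y\in\Gamma$ a potential of $R$ is bounded above by $\log(|t|^{2\mu_y}+|w|^{2\epsilon})+O(1)$. Here $\epsilon>0$, $\mu_y\geq0$, and $(t,w)$ are coordinates at $y$ with $\Gamma=\{w=0\}$. Then $R\cdot\Gamma\geq\sum\mu_y$.
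\end{lma}
\begin{proof} By Demailly's regularization, \cite{D2}, near $\Gamma$ the class of $R$ contains currents with arbitrarily small negative part, whose potentials are finite at the given point. They can be restricted to $\Gamma$, which proves the first statement.

For the second, we blow up $N$ times the point over $y$ on the strict transform of $\Gamma$. In the last chart $w=t^Nw'$, and the last exceptional divisor $\{t=0\}$ meets the curve transversally. If $N\epsilon\geq\mu_y$, we can subtract $\mu_y$ times this divisor from the pull-back of $R$ and keep it positive. We do so for each $y$ and apply the first statement.
\end{proof}

\begin{lma} All weights along the divisors $E_i$ are rational.
\end{lma}
\begin{proof} Fix $i$. A very general point of $E_i$ lies on no other $E_k$, lies on a smooth fiber of $E_i\to\pi(E_i)$, and is a point where $\varphi$ has Lelong number zero. Let $\Gamma$ be a smooth projective curve through such a point, inside the fiber.

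For $a\in W_i\cap[0,1)$, let $F^a$ be the bundle $F_b$ with $b_i=a$ and all other entries zero. For small $\epsilon>0$, the quotient $Q_a=F^a/F^{a+\epsilon}$ is a vector bundle on $E_i$, say of rank $\rho$. It is locally spanned by the $u_j$ with $j$ in $J=\{j;\ a_{j,i}=a\}$. Using one frame at each $y\in\Gamma$, we put
$$
\sigma_y=\sum_{j\in J}\sum_{k\neq i}a_{j,k}\,(E_k\cdot\Gamma)_y,\qquad d(a)=\deg(Q_a|_\Gamma)+\rho\,a\,E_i\cdot\Gamma+\sum_y\sigma_y.
$$
The $Q_a$ are the graded pieces of a filtration of $F_0|_{E_i}$, so (\ref{det}) gives $\sum_ad(a)=0$. We claim that each $d(a)\leq0$, and hence that they all vanish.

Choose a line subbundle $N$ of $\Lambda^\rho F^a|_\Gamma$ whose map to $\det Q_a|_\Gamma$ is not identically zero. If $n_y$ is the order of vanishing of this map at $y$, then $\sum n_y=\deg(Q_a|_\Gamma)-\deg N$. The subbundle defines a lift $\tilde\Gamma$ of $\Gamma$ to the space of lines in $\Lambda^\rho F^a$. If $\xi$ is a local frame of the tautological bundle $\OO(-1)$ on this space, then
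$$
\psi=\log\|\xi\|^2-\rho\,a\log|z_i|^2
$$
is plurisubharmonic. These functions are potentials of a positive current $R$ with
$$
R\cdot\tilde\Gamma=-\deg N-\rho\,a\,E_i\cdot\Gamma.
$$
Let $\xi_J$ be the coefficient of $\bigwedge_{j\in J}u_j$ in $\xi$. All other elements of the natural frame of $\Lambda^\rho F^a$ have Lelong number at least $\rho a+\delta_i$ along $E_i$. So, with $\Phi=|\xi_J|^2\prod_{j\in J}\prod_{k\neq i}|z_k|^{2a_{j,k}}$, Theorem 1.2(b) gives
$$
\rho\,\varphi+\log\Phi-C\leq\psi\leq\log(\Phi+|z_i|^{2\delta_i})+C.
$$
By the lower bound, $R$ has Lelong number zero at a very general point of $\tilde\Gamma$. By the upper bound, Lemma 4.1 applies with $\mu_y=n_y+\sigma_y$. Its conclusion is exactly that $d(a)\leq0$.

Now suppose that some weight is irrational. Choose a $\Q$-linear map $\theta:\R\to\R$ which vanishes on $\Q$ and is positive on this weight. Put $m_k=\max_{W_k}\theta$ and $M=\sum m_kE_k$. Then $\lambda=\max m_k/\alpha_k$ is positive. Take $i$ where this maximum is attained, and $a\in W_i\cap[0,1)$ with $\theta(a)=m_i$. Applying $\theta$ to the equation $d(a)=0$, we get
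$$
0=\rho\,m_iE_i\cdot\Gamma+\sum_y\theta(\sigma_y)\leq\rho\,M\cdot\Gamma.
$$
On the other hand, $\lambda A-M$ is effective and its support does not contain $\Gamma$. So $M\cdot\Gamma\leq\lambda A\cdot\Gamma<0$, a contradiction.
\end{proof}

For the next step we recall that a bundle on a projective manifold is {\it numerically flat} if it is nef together with its dual. By \cite[Theorem 1.18]{DPS}, it then has a filtration with unitary flat quotients. By Simpson's work, \cite[Section 3]{S2} (see also \cite{Deng}), it carries a flat holomorphic connection of the form $\nabla_0+\beta$ in a suitable smooth splitting of the filtration. Here $\nabla_0=\partial_0+\dbar_0$ is the unitary connection on the graded bundle, and $\beta$ is a strictly triangular $(0,1)$-form with $\partial_0\beta=0$.

Every global holomorphic section is parallel for such a connection. Indeed, by induction along the filtration, its components are killed by $\partial_0\dbar_0$, and hence by $\nabla_0$. The form of the connection is preserved by pull-backs and by taking Hom. So the connection is unique and commutes with pull-backs and isomorphisms.

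\begin{lma} All weights are integers, and $F_0$ is trivial on each component of $Z$.
\end{lma}
\begin{proof} Let $m$ be a common denominator of the weights. By Kawamata's covering lemma, \cite[Theorem 17]{Ka}, there is a finite Galois cover $\tau:Y'\to Y$, with group $G$ and $Y'$ smooth, which is locally given by $z_k=\zeta_k^m$ for some of the coordinates. These include the coordinates defining the exceptional divisor, and $Z'=\tau^{-1}(Z)$ has simple normal crossings.

By Theorem 1.2(b) and Lemma 2.1, the bounded sections of $\tau^*F$ form a $G$-equivariant vector bundle $F'$, with local frames $v_j=\zeta^{-ma_j}\tau^*u_j$. Its determinant is trivial by (\ref{det}). On the space of lines in $F'$, the weights $\log\|\xi\|^2$ of $\OO(1)$ are plurisubharmonic and lie between $\varphi-C$ and $C$. By Lemma 4.1, the dual of $F'$ is nef on $Z'$. As the determinant is trivial, $F'$ is numerically flat on each component of $Z'$.

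The flat connections on the components agree on their intersections. The continuous sections of $F'|_{Z'}$ that are parallel on every component therefore form a $G$-equivariant local system $\LL$ on $Z'$, whose stalks are the fibers of $F'$. Since $Z'$ is a compact neighbourhood retract, $\LL$ and the action of $G$ extend to $(\pi\tau)^{-1}(U)$ if $U$ is small.

The stabilizer of a point $y'\in Z'$ is a product of cyclic groups, one for each ramified coordinate. The factors that belong to nonexceptional coordinates fix the frame $v_j$, so they act trivially on $\LL$ near $y'$. The stabilizer of a nearby point outside the exceptional divisor is a product of such factors. Hence $\LL$ descends to a local system on $U_{reg}\setminus\{x\}$. This set is simply connected, so $\LL$ has a $G$-invariant global frame, which extends across the exceptional divisor.

It follows that all stabilizers act trivially on the fibers of $F'|_{Z'}$. But the factor belonging to $E_i$ acts on $v_j$ by the character $\zeta_i^{-ma_{j,i}}$. So all $a_j$ are zero and $F'=\tau^*F_0$. The invariant frame of $\LL$ descends to a holomorphic frame of $F_0$ on each component of $Z$.
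\end{proof}

We are now ready to finish the proof of Theorem 1.3. What remains is a descent statement of the kind proved in \cite{GKPT}. Since our bundle is only analytic, we give a direct argument. Write $K_Y=\pi^*K_X+\sum\kappa_iE_i$, where all $\kappa_i>-1$, and put
$$
\lambda=\min_i\,(\kappa_i+1)/\alpha_i.
$$
We may add to $A$ a large multiple of the divisor defined by the maximal ideal of $x$, and then perturb its coefficients rationally, keeping $-A$ $\pi$-ample. In this way we arrange that the minimum is attained at only one component $S$, and that $S\subset Z$. Then
$$
\Big\lceil\sum(\kappa_i-\lambda\alpha_i)E_i\Big\rceil=E-S=K_Y-\pi^*K_X-\lambda A+\Theta,
$$
where $E$ is effective, exceptional and does not contain $S$, and $\Theta$ has coefficients in $[0,1)$.

Let $P$ be the space of one dimensional quotients of $F_0$. Since $\det F_0$ is trivial, we have, omitting pull-backs,
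$$
\OO_P(1)+E-S\equiv K_P+\Theta+\big((r+1)\OO_P(1)-\lambda A\big)
$$
over $U$. By Lemma 4.3, $\OO_P(1)$ is nef on the fiber over $x$. So the last term is ample on this fiber, and hence over a neighbourhood of $x$. The relative Kawamata--Viehweg theorem, \cite[Theorem 3.7]{Na}, says that the higher direct images of the left hand side then vanish. Therefore
$$
R^1\pi_*\big(F_0(E-S)\big)=0
$$
near $x$. A frame of $F_0|_S$ thus extends to sections $s_1,\dots,s_r$ of $F_0(E)$ near $Z$. These are sections of $F$ over $U\setminus\Sigma$, and
$$
s_1\wedge\dots\wedge s_r=h\,e,
$$
where $h$ is holomorphic on $U$ by normality. By (\ref{det}), $e$ generates $\det F_0$, so $h\circ\pi$ does not vanish at a general point of $S$. This means that $h(x)\neq0$. Hence the $s_j$ form a frame of $F$ near $x$, and Theorem 1.3 is proved.

\medskip

Finally we prove Corollary 1.4. A quotient singularity is the quotient of a ball by a finite group acting freely in codimension one, so its tangent bundle satisfies (c). Conversely, if the tangent bundle satisfies (c), then $\tilde U$ is klt and has free tangent sheaf. By \cite[Theorem 6.1]{GKKP}, $\tilde U$ is then smooth, so $x$ is a quotient singularity.

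For the last statement, write $\omega=dd^c\chi$ and ${\rm Ric}\,\omega=dd^c\psi$, with $\chi$ and $\psi$ bounded. If the bisectional curvature is bounded from above, the metric $e^{N\chi}\omega$ on the tangent bundle is negatively curved for large $N$. Its current $T$ has the potential $nN\chi-\psi$, which extends to a bounded plurisubharmonic function on $U$. So (a) holds. If the curvature is bounded from below, the same argument applies to the cotangent bundle.

\end{document}
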